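\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{thm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{results}{Main results}
\newtheorem*{outline}{Outline of the paper}
\theoremstyle{remark}
\newtheorem*{setup}{Set-up}

\newcommand{\C}{\mathbb{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
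\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Restriction theorems for instantons on symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Mehta--Ramanathan restriction theorem to symplectic geometry: on a compact symplectic manifold with integral symplectic class, an irreducible Hermitian Yang--Mills connection defines a stable holomorphic bundle on every Donaldson curve of large degree. The almost complex structure is not assumed integrable, and the degree needed is linear in the size of the curvature. In dimension four, in the absence of reducible connections, one curve works for the whole instanton moduli space.
\end{abstract}

\section{Introduction}

A slope-stable bundle on a complex projective manifold stays stable on a general complete intersection curve of large degree. This theorem of Mehta and Ramanathan \cite{MR82,MR84} is the standard way of reducing questions about stable bundles to the case of curves. Effective versions were found by Flenner \cite{Fl}, Bogomolov \cite{Bo} and Langer \cite{La}. Through the Kobayashi--Hitchin correspondence \cite{D85,UY} it becomes a statement in gauge theory: an irreducible Hermitian Yang--Mills connection restricts to a stable bundle on such curves. In this form it enters Donaldson's non-vanishing theorem for the invariants of algebraic surfaces \cite{D90}, and the projective model of the Uhlenbeck compactification due to Le Potier \cite{LP} and Jun Li \cite{Li}.

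The gauge-theoretic statement makes sense without a complex structure. Let $(X,\omega)$ be a compact connected symplectic manifold of dimension $2n\geq 4$ such that $[\omega/2\pi]$ is integral. Choose a compatible almost complex structure $J$, with metric $g=\omega(\cdot,J\cdot)$. For a unitary connection $A$ on a Hermitian bundle $E$, we write $F_A$ for the \emph{trace-free part} of the curvature. We call $A$ \emph{Hermitian Yang--Mills} (HYM) if
\[
 F_A^{0,2}=0,\qquad F_A\wedge\omega^{n-1}=0.
\]
For $n=2$ these are the projectively anti-self-dual connections, or instantons. The role of complete intersection curves is played by the symplectic surfaces $C\subset X$, Poincar\'e dual to $[k\omega/2\pi]^{n-1}$, that were constructed by Donaldson \cite{D96} and Auroux \cite{Au}. We call them \emph{Donaldson curves of degree $k$} (Definition~\ref{def:curve}). The induced metric makes $C$ a Riemann surface, and $A$ makes $E|_C$ a holomorphic bundle. The problem is to decide whether $E|_C$ is stable when $A$ is irreducible and $k$ is large.

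To our knowledge this has remained open for non-integrable $J$, even for $\mathrm{SU}(2)$ instantons. The algebraic proofs use coherent sheaves on $X$, either to extend a destabilizing subsheaf or to form an elementary modification, and these do not exist here. An analytic approach was developed by Chen and Wentworth \cite{CW}, but it works with degenerating families of projective varieties.

\begin{results}
We solve this problem in every dimension and rank.
\begin{enumerate}[wide,labelwidth=!]
\item Our main result needs no irreducibility assumption, and the degree depends on the connection only through $\|F_A\|_\infty=\sup_X|F_A|_g$. The numbers $K,\eta$ below are the constants in the definition of a Donaldson curve.

\begin{thm}
Given $K,\eta$ and $r$, there is $k_0$ with the following property. Let $A$ be a HYM connection on a bundle $E$ of rank $r$ over $X$, and let $C$ be a $(K,\eta)$-Donaldson curve of degree
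\[
 k\geq k_0\,(1+\|F_A\|_\infty).
\]
Then $E|_C$ is polystable, and each of its holomorphic endomorphisms is the restriction of an $A$-parallel endomorphism of $E$. In particular, $E|_C$ is stable if and only if $A$ is irreducible.
\end{thm}

As in the Kobayashi--L\"ubke argument \cite{Ko}, we start from the Chern--Weil formula for the degree of a subbundle. Its curvature term does not vanish on $C$, and it is linear in the projection onto the subbundle. Using the Yang--Mills equation, we show that it is nevertheless bounded by a small multiple of the \emph{quadratic} term, the Dirichlet energy of the projection.

\item The geometric input is a \emph{local Lefschetz theorem} (Proposition~\ref{prop:lefschetz}): two points of $C$ at distance $O(k^{-1/2})$ in $X$ are joined by a path in $C$ of diameter $O(k^{-1/2})$. We obtain it by localizing Donaldson's Morse-theoretic proof of the Lefschetz hyperplane theorem \cite{D96}. It allows us to extend sections from $C$ to $X$, up to a controlled error and with controlled energy. For other results on the geometry of these submanifolds, see \cite{Gi,Mo}.

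\item Curvature is in general unbounded on a moduli space, because of bubbling. We therefore give a second criterion, involving the spectral gap of $A$. It yields a degree bound linear in the discriminant for most curves in a family (Theorem~\ref{thm:general}). It also applies without the condition $F_A^{0,2}=0$ (Theorem~\ref{thm:HE}). In dimension four it leads to the following analogue of Bogomolov's theorem, a special case of Theorem~\ref{thm:four}.

\begin{theorem*}
Let $\dim X=4$, and suppose that $\rk E$ is coprime to $c_1(E)\cdot[\omega/2\pi]$. There is $k_1$ such that every instanton on $E$ restricts to a stable bundle on every $(K,\eta)$-Donaldson curve of degree $k\geq k_1$.
\end{theorem*}

\item Restriction to a curve separates connections. Every compact subset of the moduli space of HYM connections is embedded in this way in the projective moduli space of semistable bundles on a curve (Corollary~\ref{cor:embedding}).
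\end{enumerate}
\end{results}

\begin{outline}
Section~\ref{sec:prelim} collects the results that we quote. In Section~\ref{sec:geometry} we prove the local Lefschetz theorem and deduce a Poincar\'e inequality on Donaldson curves. The restriction theorems are proved in Section~\ref{sec:restriction} and applied to moduli spaces in Section~\ref{sec:moduli}.
\end{outline}

\section{Preliminaries}\label{sec:prelim}

Fix a Hermitian line bundle $L$ on $X$ with a unitary connection of curvature $-i\omega$. Set $g_k=kg$ and $\omega_k=k\omega$. Unless we say otherwise, \emph{norms, balls and volumes are taken with respect to $g_k$}. Endomorphisms carry the Hilbert--Schmidt norm.

\subsection{Donaldson curves}

We consider the following conditions on a smooth section $s$ of $\C^m\otimes L^k$.
\begin{enumerate}[(D1)]
\item $|s|+|\nabla s|+|\nabla^2s|\leq K$ and $|\dbar s|+|\nabla\dbar s|\leq Kk^{-1/2}$.
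\item Wherever $|s|\leq\eta$, the real linear map $\nabla s$ has a right inverse of norm at most $1/\eta$.
\end{enumerate}
By the theorem of Donaldson \cite{D96} and Auroux \cite{Au}, for each $m$ there are $K,\eta>0$ for which such sections exist for all large $k$.

\begin{definition}\label{def:curve}
A \emph{$(K,\eta)$-Donaldson curve of degree $k$} is the zero set $C$ of a section of $\C^{n-1}\otimes L^k$ satisfying (D1) and (D2).
\end{definition}

For large $k$ the surface $C$ is symplectic. We orient it by $\omega$ and give it the conformal structure induced by $g$.

We write $a\lesssim b$ if $a\leq cb$ for a constant $c$ depending only on $(X,\omega,J)$, $K$, $\eta$ and the rank $r$. The same dependence is understood when we say that $k$ is large. Balls of any fixed radius converge smoothly to Euclidean balls as $k\to\infty$, so the usual estimates on them hold with uniform constants.

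\subsection{Connections}

Let $A$ be a unitary connection on $E$ and put $F=F_A$. We denote by $\nabla$ the induced connection on $\End E$, whose curvature is $[F,\cdot]$. The connection $A$ is \emph{irreducible} if $E$ has no parallel subbundle other than $0$ and $E$. Equivalently, the \emph{spectral gap}
\[
 \lambda(A)=\inf\bigl\{\|\nabla u\|^2_{L^2(g)} : u\in\Gamma(\End E),\ \tr u=0,\ \|u\|_{L^2(g)}=1\bigr\}
\]
is positive. We also set $\Lambda(A)=\|F\|^2_{L^2(g)}$. The quantities $\|F\|_\infty$, $\lambda$ and $\Lambda$ always refer to $g$. For $g_k$ they become $\|F\|_\infty/k$, $\lambda/k$ and $k^{n-2}\Lambda$.

If $A$ is HYM, then $*_gF=-F\wedge\omega^{n-2}/(n-2)!$ by linear algebra. Since $d\omega=0$, the Bianchi identity gives the Yang--Mills equation $d_A^*F=0$. Moreover $\Lambda(A)$ is topological:
\begin{equation}\label{eq:energy}
 \Lambda(A)=\frac{4\pi^2}{r\,(n-2)!}\,\bigl(2rc_2(E)-(r-1)c_1(E)^2\bigr)\cdot[\omega]^{n-2}.
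\end{equation}

Let $S\subset E|_C$ be a non-zero holomorphic subbundle and $P$ the orthogonal projection onto it. With $\mu=\deg/\rk$, the Chern--Weil formula \cite{Ko} reads
\begin{equation}\label{eq:CW}
 4\pi\rk(S)\bigl(\mu(S)-\mu(E|_C)\bigr)=2i\,I(P)-\En(P),
\end{equation}
where
\[
 I(P)=\int_C\tr(PF),\qquad \En(P)=\int_C|\nabla P|^2 .
\]

We use three results from gauge theory. In each of them the radius $t$ is fixed, $k$ is large, and the constants may depend on $t$.
\begin{enumerate}[(U1)]
\item \emph{Coulomb gauge} \cite{Uh,We}. If $\sup_B|F|$ is small enough on $B=B(x,t)$, then $E|_B$ has a unitary trivialization in which $\nabla=d+[a,\cdot]$, where $a$ is $\mathfrak{su}(r)$-valued, $d^*a=0$, the normal component of $a$ vanishes on $\partial B$, and
$\sup_B|a|+\|a\|_{W^{1,4n}(B)}\lesssim\sup_B|F|$.
\item \emph{$\varepsilon$-regularity} \cite{Na}. If $d_A^*F=0$, then
$\min\{1,\sup_{B(x,t)}|F|^2\}\lesssim\int_{B(x,t+1)}|F|^2$.
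\item \emph{Hessian estimate} \cite{NV}. If $d_A^*F=0$ and $\int_{B(x,2t)}|F|^2\leq\Lambda$, then $\int_{B(x,t)}|\nabla^2F|\leq c(\Lambda)$, where $c(\Lambda)$ is independent of $A$, $x$ and $k$.
\end{enumerate}
The last one is needed only for Theorem~\ref{thm:four}.

\section{The geometry of Donaldson curves}\label{sec:geometry}

Throughout this section $C=s^{-1}(0)$ is a $(K,\eta)$-Donaldson curve of large degree.

\subsection{Local structure and equidistribution}

By (D1), (D2) and the implicit function theorem, there is a uniform $\varepsilon\in(0,1)$ with the following properties. For $y\in C$, the set $C\cap B(y,\varepsilon)$ is a disc, given in normal coordinates by a graph of bounded $C^2$-norm and uniformly bi-Lipschitz to a Euclidean disc. The nearest point projection onto $C$ is defined and continuous on the $\varepsilon$-neighbourhood of $C$. It follows that $C$ has bounded area in any ball of fixed radius.

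Where $0<|s|\leq\eta$, condition (D2) gives $|d|s||\geq\eta$. Following the descending gradient of $|s|$, we obtain
\begin{equation}\label{eq:dist}
 |s(x)|\geq\eta\min\{1,\dist(x,C)\}.
\end{equation}
The next lemma is a local form of Donaldson's equidistribution estimate \cite{D96}.

\begin{lemma}\label{lem:current}
There is a $(2n-3)$-form $T$ on $X\setminus C$, with $\int_{B(x,1)}|T|\lesssim1$ for all $x\in X$, such that every smooth $2$-form $\varphi$ satisfies
\[
 \int_C\varphi=\int_X(\omega_k/2\pi)^{n-1}\wedge\varphi+\int_XT\wedge d\varphi .
\]
\end{lemma}
\begin{proof}
The Euler form of $\C^{n-1}\otimes L^k$ is $(\omega_k/2\pi)^{n-1}$. Take for $T$, with the appropriate sign, the pull-back by $s/|s|$ of Chern's transgression form on the unit sphere bundle \cite{Ch}. The formula follows from Stokes' theorem on $\{|s|\geq t\}$ as $t\to0$.

The form $T$ is a universal polynomial in $s/|s|$, its covariant derivative and the curvature $-i\omega_k$. Hence $|T|\lesssim|s|^{3-2n}$. Inside a unit ball, the $t$-neighbourhood of $C$ has volume $\lesssim t^{2n-2}$. The integral bound now follows from \eqref{eq:dist}.
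\end{proof}

\begin{lemma}\label{lem:dense}
There is a uniform $\rho_0$ such that every ball of radius $\rho_0$ meets $C$.
\end{lemma}
\begin{proof}
Suppose that $B(x,t)$ misses $C$, where $t\geq1$ and $k$ is large with respect to $t$. Choose $\chi\geq0$ supported in this ball, equal to $1$ on $B(x,t/2)$, with $|d\chi|\leq4/t$. Lemma~\ref{lem:current} applied to $\chi\omega_k$ gives
\[
 t^{2n}\lesssim\int_X\chi\,\omega_k^n\lesssim t^{-1}\int_{B(x,t)}|T|\lesssim t^{2n-1},
\]
with constants independent of $t$. This fails for a sufficiently large fixed $t$.
\end{proof}

\subsection{A local Lefschetz theorem}

\begin{prop}\label{prop:lefschetz}
For every $\rho>0$ there is $R>\rho$ such that, for $k$ large with respect to $\rho$, any two points $x,y\in C$ with $\dist(x,y)<\rho$ are joined by a path in $C\cap B(x,R+1)$.
\end{prop}
\begin{proof}
Put $M=2\log K+(\rho+1)^2/4$. Choose $R>\max\{\rho,1/\varepsilon\}$ so large that $\delta=\eta/(R+2)$ satisfies
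\begin{equation}\label{eq:R}
 2\log\delta+(R-1)^2/4>M .
\end{equation}
Let $z$ be normal coordinates centred at $x$. By Sard's theorem there is a vector $z_0$ with $|z_0|<1/2$ for which
\[
 \psi=\log|s|^2+|z-z_0|^2/4
\]
is a Morse function on $B(x,R+1)\setminus C$.

Where $0<|s|\leq\delta$, the gradient of the first summand has norm at least $2\eta/\delta=2(R+2)$. For large $k$, the gradient of the second has norm at most $(R+2)/2$. Thus $\psi$ has no critical point in this region, and $|s|$ has strictly negative derivative there along the descending gradient flow of $\psi$.

We claim that each critical point of $\psi$ has index at least $2$. For a function $\phi$ and a unit vector $w$, set
\[
 \mathcal{L}_\phi(w)=\nabla^2\phi(w,w)+\nabla^2\phi(Jw,Jw).
\]
We have $|\nabla J|=O(k^{-1/2})$. Together with (D1), this shows that for unit vectors $w,w'$
\[
 \nabla_{Jw}s=i\nabla_ws+O(k^{-1/2}),\qquad
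 \nabla^2_{w',Jw}s=i\nabla^2_{w',w}s+O(k^{-1/2}).
\]
Commuting derivatives with the help of the curvature $-i\omega_k$ gives $\nabla^2_{w,w}s+\nabla^2_{Jw,Jw}s=-s+O(k^{-1/2})$. Therefore, where $|s|\geq\delta$,
\[
 \mathcal{L}_{\log|s|^2}(w)=4\,\frac{|s|^2|\partial s(w)|^2-|\langle\partial s(w),s\rangle|^2}{|s|^4}-2+O(\delta^{-4}k^{-1/2}).
\]
The fraction vanishes on the complex subspace $W=\{w:\partial s(w)\in\C s\}$, whose complex dimension is at least $n-(n-2)=2$. The second summand of $\psi$ contributes $1+o(1)$ to $\mathcal{L}_\psi(w)$ as $k\to\infty$. So $\mathcal{L}_\psi<0$ on the unit vectors of $W$. If a critical point had index at most $1$, its Hessian would be non-negative on a real hyperplane. That hyperplane contains a complex line of $W$, which is a contradiction. This proves the claim.

The points whose descending trajectories converge to a critical point thus form a countable union of submanifolds of codimension at least $2$. Choose a path from $x$ to $y$ in $B(x,\rho)$ avoiding them, and consider a point of this path with $|s|>\delta$. There $\psi\leq M$. By \eqref{eq:R}, its trajectory stays in $B(x,R)$ as long as $|s|\geq\delta$. As it does not converge to a critical point, it reaches $\{|s|=\delta\}$ in finite time, and it crosses this hypersurface transversally. The arrival time, extended by zero on $\{|s|\leq\delta\}$, is therefore continuous along the path.

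Flowing each point for this time, we obtain a path from $x$ to $y$ in $B(x,R)\cap\{|s|\leq\delta\}$. By \eqref{eq:dist} it lies within distance $1/(R+2)<\varepsilon$ of $C$. Its nearest point projection is the required path.
\end{proof}

Together with Lemma~\ref{lem:dense}, this recovers the fact that $C$ is connected.

\begin{cor}\label{cor:poincare}
For every $\rho>0$ there are $R>\rho$ and $c>0$ such that the following holds for $k$ large with respect to $\rho$. For each $x\in C$ there is an open set $\Omega\subset C$ with $C\cap B(x,\rho)\subset\Omega\subset B(x,R)$, on which all smooth vector-valued functions $w$ satisfy
\[
 \int_\Omega\int_\Omega|w(y)-w(y')|^2\leq c\int_\Omega|dw|^2 .
\]
\end{cor}
\begin{proof}
By Proposition~\ref{prop:lefschetz}, $C\cap B(x,\rho)$ lies in a connected set $\Gamma\subset C$ of bounded diameter in $X$. Take a maximal $\varepsilon/4$-separated subset $\{y_j\}$ of $\Gamma$, and let $\Omega$ be the union of the discs $D_j=C\cap B(y_j,\varepsilon)$. Their number is bounded.

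Join $j$ to $l$ when $\dist(y_j,y_l)<\varepsilon/2$. The resulting graph is connected, since the balls $B(y_j,\varepsilon/4)$ cover $\Gamma$. For joined indices, the area of $D_j\cap D_l$ is bounded below. The Poincar\'e inequality on these two discs then bounds the squared difference of the means of $w$ on them by a multiple of $\int_\Omega|dw|^2$. Summing along paths in the graph, and using the Poincar\'e inequality on each disc once more, gives the result.
\end{proof}

\section{Restriction theorems}\label{sec:restriction}

We first approximate a field of projections on $C$ by a section of $\End E$ over $X$. The construction is a covariant version of the usual discretization method for transferring Poincar\'e inequalities, as in \cite{CS}. We then estimate $I(P)$ in two ways.

\begin{setup}
Let $\{x_i\}$ be a maximal $1$-separated subset of $C$, and put $\rho=\rho_0+2$ and $U_i=B(x_i,\rho)$. By Lemma~\ref{lem:dense} there is a partition of unity $\{\chi_i\}$ on $X$, subordinate to $\{U_i\}$, with $|d\chi_i|\lesssim1$. Write $j\sim i$ if $U_j$ meets $U_i$. Corollary~\ref{cor:poincare}, applied with radius $3\rho$, gives $R$ and domains
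\[
 C\cap B(x_i,3\rho)\subset\Omega_i\subset B(x_i,R).
\]
Set $B_i=B(x_i,2R)$. Each of these balls meets a bounded number of the others.

Let $A$ be a unitary connection with $F\wedge\omega^{n-1}=0$, and put $f_i=\sup_{B_i}|F|$. Call $i$ \emph{good} if $f_i\leq f_0$ and \emph{bad} otherwise, where $f_0\in(0,1)$ is a sufficiently small uniform constant. For good $i$, fix a Coulomb gauge on $B_i$ as in (U1). Finally, let $P$ be a smooth field of orthogonal projections of $E|_C$.
\end{setup}

\subsection{Extension of projections}

\begin{lemma}\label{lem:local}
For good $i$ there is a field of orthogonal projections $p_i$ on $B_i$, constant in the Coulomb gauge and of the same rank as $P$, such that $\int_{\Omega_i}|P-p_i|^2\lesssim q_i$, where
\[
 q_i=\int_{\Omega_i}|\nabla P|^2+\sup_{B(x_i,R)}|\nabla p_i|^2 .
\]
Moreover $|\nabla p_i|\lesssim f_i$.
\end{lemma}
\begin{proof}
View $P$ as a matrix-valued function on $\Omega_i$. By Corollary~\ref{cor:poincare}, one of its values $p_i$ satisfies $\int_{\Omega_i}|P-p_i|^2\lesssim\int_{\Omega_i}|dP|^2$. We have $\nabla p_i=[a,p_i]$ with $|a|\lesssim f_i$, and along $C$
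\[
 dP=\nabla P-\nabla p_i-[a,P-p_i].
\]
For small $f_0$ the contribution of the last term is absorbed into the left-hand side.
\end{proof}

For bad $i$ we set $p_i=0$ and $q_i=1$. Define
\[
 v=\sum_j\chi_jp_j\in\Gamma(X,\End E),\qquad Q_i=\sum_{j\sim i}q_j,\qquad Q=\sum_iq_i ,
\]
and note that $\sum_iQ_i\lesssim Q$.

\begin{lemma}\label{lem:extension}
For $j\sim i$ we have
\begin{equation}\label{eq:sup}
 \sup_{U_i}\bigl(|p_j-p_i|^2+|\nabla p_j|^2+|v-p_i|^2+|\nabla v|^2\bigr)\lesssim Q_i .
\end{equation}
In particular $\int_X|\nabla v|^2\lesssim Q$. Furthermore,
\begin{equation}\label{eq:I}
 I(P)=\sum_i\int_C\chi_i\tr\bigl((P-p_i)F\bigr)+\int_XT\wedge\tr(\nabla v\wedge F).
\end{equation}
\end{lemma}
\begin{proof}
Since $U_i\subset B(x_j,3\rho)$, we have $|\nabla p_j|^2\leq q_j$ on $U_i$. The set $C\cap U_i$ lies in $\Omega_i\cap\Omega_j$ and its area is bounded below. Comparing $p_i$ and $p_j$ with $P$, we find a point of this set where $|p_j-p_i|^2\lesssim q_i+q_j$. Integrating $\nabla(p_j-p_i)$ along paths in $U_i$ extends this bound to all of $U_i$. The remaining terms in \eqref{eq:sup} are controlled by the identities
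\begin{equation}\label{eq:dv}
 v-p_i=\sum_{j\sim i}\chi_j(p_j-p_i),\qquad
 \nabla v=\sum_{j\sim i}\bigl(d\chi_j\otimes(p_j-p_i)+\chi_j\nabla p_j\bigr)
\end{equation}
on $U_i$. For \eqref{eq:I}, write $P=\sum_i\chi_i(P-p_i)+v$ on $C$ and apply Lemma~\ref{lem:current} to $\varphi=\tr(vF)$. Here $\varphi\wedge\omega^{n-1}=0$, and $d\varphi=\tr(\nabla v\wedge F)$ by the Bianchi identity.
\end{proof}

\subsection{Connections of bounded curvature}

In this subsection $A$ is HYM and $f=\|F\|_\infty/k$ is smaller than a suitable uniform constant. In particular all indices are good. The aim is to show that $p_i$ almost commutes with the curvature. Set
\[
 m_i=\|[F,p_i]\|_{L^2(B_i)} .
\]

\begin{lemma}\label{lem:elliptic}
We have
$\|\nabla p_i\|_{L^2(B_i)}+\sup_{B(x_i,R)}\bigl(|\nabla p_i|+|[F,p_i]|\bigr)\lesssim m_i$.
\end{lemma}
\begin{proof}
Let $b=\nabla p_i=[a,p_i]$. As $p_i$ is constant, $b$ is coclosed and its normal component vanishes on $\partial B_i$. The standard estimate for such $1$-forms on a ball gives $\|b\|_{L^2}\lesssim\|db\|_{L^2}$. Now
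\begin{equation}\label{eq:db}
 [F,p_i]=db+a\wedge b+b\wedge a,
\end{equation}
and $|a|\lesssim f$. For small $f$ we deduce that $\|b\|_{L^2(B_i)}\lesssim m_i$.

In the Coulomb gauge, the equation $d_A^*F=0$ is a semilinear elliptic system for $a$ whose principal part is the Hodge Laplacian. Starting from the bound in (U1), elliptic regularity bounds each derivative of $a$ uniformly on $B(x_i,3R/2)$. The system is invariant under conjugation by constant unitary matrices. Differentiating along the one-parameter group $\exp(\sqrt{-1}\,tp_i)$, we see that $b$ solves the linearized system at $a$. This is a homogeneous linear elliptic system with uniformly controlled coefficients, so
\[
 \|b\|_{C^1(B(x_i,R))}\lesssim\|b\|_{L^2(B_i)}\lesssim m_i .
\]
The bound on $[F,p_i]$ follows from \eqref{eq:db}.
\end{proof}

\begin{lemma}\label{lem:commutator}
We have $Q\lesssim\En(P)$ and $\sum_im_i^2\lesssim f\,\En(P)$.
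\end{lemma}
\begin{proof}
Since $d_A^*F=0$, the Leibniz rule gives $|d_A^*[F,v]|\lesssim f|\nabla v|$. Using $[F,v]=d_A\nabla v$ and integrating by parts on $X$, we obtain
\begin{equation}\label{eq:comm}
 \int_X|[F,v]|^2=\int_X\langle\nabla v,d_A^*[F,v]\rangle\lesssim f\int_X|\nabla v|^2\lesssim fQ .
\end{equation}
Apply the Poincar\'e inequality on $B_i$ to the function $|v-p_i|$. By Kato's inequality, \eqref{eq:sup} and Lemma~\ref{lem:elliptic},
\[
 \|v-p_i\|_{L^2(B_i)}\lesssim\|\nabla(v-p_i)\|_{L^2(B_i)}+\sup_{U_i}|v-p_i|
 \lesssim\|\nabla v\|_{L^2(B_i)}+m_i+Q_i^{1/2}.
\]
On the other hand $m_i\leq\|[F,v]\|_{L^2(B_i)}+2f\|v-p_i\|_{L^2(B_i)}$. For small $f$ these two inequalities give
\[
 m_i^2\lesssim\int_{B_i}|[F,v]|^2+f^2\Bigl(\int_{B_i}|\nabla v|^2+Q_i\Bigr).
\]
Summing over $i$ and using \eqref{eq:comm}, we get $\sum_im_i^2\lesssim fQ$. The definition of $q_i$ and Lemma~\ref{lem:elliptic} then yield
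\[
 Q\lesssim\En(P)+\sum_im_i^2\lesssim\En(P)+fQ .
\]
For small $f$ the last term is absorbed, and both claims follow.
\end{proof}

\begin{prop}\label{prop:quadratic}
We have $|I(P)|\lesssim f^{1/2}\,\En(P)$.
\end{prop}
\begin{proof}
For an orthogonal projection $p$ and a matrix $w$, put $D_p(w)=pw+wp-w$. With respect to the block decomposition defined by $p$, the diagonal part of $w$ has norm $|D_p(w)|$, and the off-diagonal part of a matrix $G$ has norm $|[G,p]|$. Hence
\begin{equation}\label{eq:blocks}
 |\tr(wG)|\leq|D_p(w)|\,|G|+|w|\,|[G,p]| .
\end{equation}
If $p'$ is another field of projections, then $p'^2=p'$ and its derivative give
\[
 D_p(p'-p)=-(p'-p)^2,\qquad D_p(\nabla p')=(p-p')\nabla p'+(\nabla p')(p-p').
\]
Take $p=p_i$. Then $|D_p(P-p_i)|\leq|P-p_i|^2$ on $C\cap U_i$. By \eqref{eq:dv} and \eqref{eq:sup}, we also have $|D_p(\nabla v)|\lesssim Q_i$ on $U_i$. Applying \eqref{eq:blocks} to the components of $F$, and using Lemmas~\ref{lem:local} and~\ref{lem:elliptic}, we find
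\[
 \int_{C\cap U_i}\bigl|\tr\bigl((P-p_i)F\bigr)\bigr|+\sup_{U_i}|\tr(\nabla v\wedge F)|\lesssim fQ_i+m_iQ_i^{1/2}.
\]
Insert this in \eqref{eq:I} and recall that $\int_{U_i}|T|\lesssim1$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:commutator} give
\[
 |I(P)|\lesssim fQ+\Bigl(\sum_im_i^2\Bigr)^{1/2}Q^{1/2}\lesssim f^{1/2}\En(P).\qedhere
\]
\end{proof}

\begin{proof}[Proof of the Main Theorem]
We have $f\leq1/k_0$. Choose $k_0$ so large that all the preceding estimates apply and that Proposition~\ref{prop:quadratic} gives $|I(P)|\leq\En(P)/4$. For a non-zero holomorphic subbundle $S\subset E|_C$ with projection $P$, formula \eqref{eq:CW} becomes
\[
 4\pi\rk(S)\bigl(\mu(S)-\mu(E|_C)\bigr)\leq-\tfrac12\En(P).
\]
Thus $E|_C$ is semistable. If $\mu(S)=\mu(E|_C)$, then $\En(P)=0$, and $Q=0$ by Lemma~\ref{lem:commutator}. By Lemmas~\ref{lem:local} and~\ref{lem:extension}, $v$ is then a parallel projection on $X$ with $v|_C=P$. So every subbundle of $E|_C$ of slope $\mu(E|_C)$ is the restriction of a parallel subbundle of $E$.

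Write $E=\bigoplus E_\alpha$ as an orthogonal sum of irreducible parallel subbundles. Each $E_\alpha|_C$ is a holomorphic direct summand of a semistable bundle, so it has slope $\mu(E|_C)$. By the previous paragraph it is stable. Hence $E|_C$ is polystable, and the endomorphisms of $E_\alpha|_C$ are scalars.

Finally, let $\phi\colon E_\alpha|_C\to E_\beta|_C$ be holomorphic, with $\alpha\neq\beta$. Its graph has slope $\mu(E|_C)$, so it extends to a parallel subbundle of $E$. Parallel transport from a point of $C$ shows that this subbundle is the graph of a parallel homomorphism $E_\alpha\to E_\beta$, which extends $\phi$.
\end{proof}

\subsection{Connections with a spectral gap}

We return to an arbitrary unitary connection with $F\wedge\omega^{n-1}=0$ and allow bad indices. Set
\[
 N(A,C)=\sum_i\min\{1,f_i^2\}+\sum_{i\text{ bad}}\int_{C\cap U_i}|F| .
\]

\begin{prop}\label{prop:gap}
If $k$ is large and $E|_C$ is not stable, then
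$k^{n-1}\min\{\lambda(A),k\}\lesssim N(A,C)$.
\end{prop}
\begin{proof}
Write $N=N(A,C)$ and $\lambda=\lambda(A)$; we may assume $\lambda>0$. Let $P$ be the projection onto a subbundle of rank $0<\ell<r$ and slope at least $\mu(E|_C)$. Then $\En(P)\leq2|I(P)|$ by \eqref{eq:CW}. The number of bad indices is at most $N/f_0^2$, so Lemma~\ref{lem:local} gives $Q\lesssim\En(P)+N$. The section $v$ is supported in the union of the $U_i$ with $i$ good. Therefore \eqref{eq:I} and \eqref{eq:sup} give
\[
 |I(P)|\lesssim\sum_{i\text{ good}}f_iQ_i^{1/2}+\sum_{i\text{ bad}}\int_{C\cap U_i}|F|\lesssim N^{1/2}Q^{1/2}+N .
\]
It follows that $Q\lesssim N^{1/2}Q^{1/2}+N$, and so $Q\lesssim N$.

Let $v^\circ$ be the trace-free part of $v$. For good $i$, the trace-free part of $p_i$ has squared norm $\ell(r-\ell)/r\geq1/2$. By \eqref{eq:sup} we get $1\lesssim|v^\circ|^2+Q_i$ on $U_i$. The same holds for bad $i$, because then $Q_i\geq1$. Integrating over $X$,
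\[
 k^n\lesssim\int_X|v^\circ|^2+Q\lesssim\frac{k}{\lambda}\int_X|\nabla v|^2+Q\lesssim\Bigl(\frac k\lambda+1\Bigr)N.\qedhere
\]
\end{proof}

The first consequence concerns the Hermitian--Einstein equation with no condition on $F^{0,2}$, which was studied on almost complex manifolds by de Bartolomeis and Tian \cite{dBT}.

\begin{theorem}\label{thm:HE}
There is a uniform $k_0$ such that, if $A$ is irreducible and $F_A\wedge\omega^{n-1}=0$, then $E|_C$ is stable for every $(K,\eta)$-Donaldson curve of degree
\[
 k\geq k_0\bigl(1+\|F_A\|_\infty+\|F_A\|_\infty^2/\lambda(A)\bigr).
\]
\end{theorem}
\begin{proof}
For $k_0\geq1/f_0$ there are no bad indices. The number of indices is $\lesssim k^n$, so $N(A,C)\lesssim k^{n-2}\|F_A\|_\infty^2$. For large $k_0$ the inequality of Proposition~\ref{prop:gap} cannot hold.
\end{proof}

For HYM connections the supremum can be replaced by the topological quantity \eqref{eq:energy}, provided that the curve is allowed to move. Adjusting $K$ and $\eta$ if necessary, take a section $\sigma$ of $\C^{n+1}\otimes L^k$ satisfying (D1) and (D2). Then $|\sigma|\geq\eta$ everywhere, because $\nabla\sigma$ cannot be surjective. Let $\Pi$ be the ball of radius $\min\{1,\eta/2K\}$ in $\Hom(\C^{n+1},\C^{n-1})$. For $t\in\Pi$, the zero set $C_t$ of $s_t=s+t\sigma$ is a $(2K,\eta/2)$-Donaldson curve.

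\begin{theorem}\label{thm:general}
Let $A$ be an irreducible HYM connection and let $k$ be large. Then $E|_{C_t}$ is stable for all $t\in\Pi$ outside a set of measure
\[
 \lesssim\frac{\Lambda(A)}{k\min\{\lambda(A),k\}} .
\]
\end{theorem}
\begin{proof}
We use the Set-up with the constants $(2K,\eta/2)$. Put $e=\int_X|F|^2=k^{n-2}\Lambda(A)$, and let $Z$ be the set of $x\in X$ with $\sup_{B(x,3R)}|F|>f_0$. This set does not depend on $t$, and it contains $U_i$ for each bad $i$. By (U2) we have $\vol(Z)\lesssim e$ and $\sum_i\min\{1,f_i^2\}\lesssim e$. Hence
\begin{equation}\label{eq:Nt}
 N(A,C_t)\lesssim e+\int_{C_t\cap Z}|F| .
\end{equation}
The derivative of $s_t(x)$ in $x$ is bounded, and its derivative in $t$ has a bounded right inverse. The coarea formula for the two projections of $\{(t,x):s_t(x)=0\}$ therefore gives
\[
 \int_\Pi\Bigl(\int_{C_t\cap Z}|F|\Bigr)dt\lesssim\int_Z|F|\leq\vol(Z)^{1/2}e^{1/2}\lesssim e .
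\]
Now apply Markov's inequality to the right-hand side of \eqref{eq:Nt} and use Proposition~\ref{prop:gap}.
\end{proof}

\section{Moduli spaces of Hermitian Yang--Mills connections}\label{sec:moduli}

Fix $E$ and a unitary connection $\theta$ on $\det E$. Let $M$ be the space of HYM connections on $E$ inducing $\theta$, modulo unitary gauge transformations of determinant one, with the $C^\infty$ topology. For $b>0$, let $M_b\subset M$ be defined by $\|F_A\|_\infty\leq b$. This set is compact by Uhlenbeck's compactness theorem for Yang--Mills connections with bounded curvature \cite{Uh,We}, and every compact subset of $M$ lies in some $M_b$.

For a Donaldson curve $C$, let $M_C$ be the moduli space of semistable bundles of rank $r$ on $C$ with determinant $(\det E|_C,\dbar_\theta)$. It is a projective variety whose points are the isomorphism classes of polystable bundles \cite{Se}.

\begin{cor}\label{cor:embedding}
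There is a uniform $k_0$ such that, for every $(K,\eta)$-Donaldson curve $C$ of degree $k\geq k_0(1+b)$, restriction to $C$ is a homeomorphism of $M_b$ onto a closed subset of $M_C$. The irreducible connections are exactly those that map to stable points.
\end{cor}
\begin{proof}
The map is defined by the Main Theorem, which also gives the last assertion. It is continuous, since the class in $M_C$ of a semistable bundle depends continuously on its $\dbar$-operator. As $M_b$ is compact, it remains to prove injectivity.

Suppose that $A$ and $A'$ have the same image. Their restrictions are polystable, hence isomorphic. Both connections induce $\theta$, so $A\oplus A'$ is HYM with trace-free curvature $F_A\oplus F_{A'}$. By the Main Theorem in rank $2r$, the isomorphism extends to a parallel isomorphism $(E,A)\to(E,A')$. Its unitary polar part is parallel too, and has constant determinant. After multiplication by a constant, it is a gauge transformation of determinant one.
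\end{proof}

\subsection{Instantons on four-manifolds}

We finish with the case $n=2$, where one curve suffices for the whole of $M$, even when curvature concentrates at points of the curve.

\begin{theorem}\label{thm:four}
Let $\dim X=4$. Suppose that every instanton of rank $r$, with determinant $(\det E,\theta)$ and second Chern number at most $c_2(E)$, is irreducible. This holds, for instance, if $r$ is coprime to $c_1(E)\cdot[\omega/2\pi]$. Then there is $k_1$ such that, for every $(K,\eta)$-Donaldson curve $C$ of degree $k\geq k_1$, restriction defines a continuous map from all of $M$ to the stable locus of $M_C$.
\end{theorem}
\begin{proof}
A parallel subbundle $S$ for such an instanton satisfies $r\,c_1(S)\cdot[\omega]=\rk(S)\,c_1(E)\cdot[\omega]$, because $F\wedge\omega=0$. This proves the assertion about the coprime case. By Proposition~\ref{prop:gap}, it now suffices to bound $\lambda(A)$ away from zero and $N(A,C)$ from above, uniformly in $A\in M$ and in $C$.

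Suppose that there are $A_j\in M$ and trace-free sections $u_j$ with $\|u_j\|_{L^2(g)}=1$ and $\|\nabla_{A_j}u_j\|_{L^2(g)}\to0$. We use Uhlenbeck's compactness and removable singularity theorems \cite[\S4.4]{DK}. After passing to a subsequence and changing gauge, $A_j$ converges smoothly outside a finite set to an instanton $A_\infty$ on $X$, with the same determinant and with second Chern number at most $c_2(E)$. By the Kato and Sobolev inequalities the $u_j$ are bounded in $L^4(g)$, so no $L^2$-mass is lost near this finite set. By Rellich's theorem a subsequence converges to a non-zero trace-free endomorphism, which is $A_\infty$-parallel outside the finite set. It extends across these points by parallel transport. This contradicts the irreducibility of $A_\infty$, so $\inf_M\lambda>0$.

The energy $\Lambda=\Lambda(A)$ is constant on $M$ by \eqref{eq:energy}, and for $n=2$ it equals $\int_X|F|^2$. By (U2), both $\sum_i\min\{1,f_i^2\}$ and the number of bad indices are $\lesssim\Lambda$. It remains to bound $\int_{C\cap U_i}|F|$ for each $i$.

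The set $C\cap U_i$ is covered by a bounded number of discs, each of which is a $C^2$-bounded graph and lies in a $C^2$-bounded real hypersurface. Apply the trace inequality from $W^{1,1}$ to $L^1$ first to $|F|$ on this hypersurface, and then to $|F|$ and $|\nabla F|$ on the ambient ball. With Kato's inequality we obtain
\[
 \int_{C\cap U_i}|F|\lesssim\int_{B(x_i,R)}\bigl(|F|+|\nabla F|+|\nabla^2F|\bigr)\lesssim\int_{B_i}\bigl(|F|+|\nabla^2F|\bigr).
\]
The second step is the inequality $\int_0^1|\phi'|\lesssim\int_0^1(|\phi|+|\phi''|)$, applied to $F$ in parallel frames along unit geodesics and integrated over their initial conditions. By (U3) and the Cauchy--Schwarz inequality, the right-hand side is bounded in terms of $\Lambda$.
\end{proof}

\begin{remark}
The number $k_1$ does not depend on $\theta$. Indeed, adding a scalar $1$-form to $A$ leaves $F_A$ unchanged and twists $E|_C$ by a line bundle. In the algebraic theorems \cite{Bo,La}, the degree depends only on the rank and the Chern classes, with no hypothesis on reducibles. In the presence of reducibles, or when $n>2$, our bounds also involve either $\|F_A\|_\infty$ or $\lambda(A)$, and we do not know whether this can be avoided.
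\end{remark}

\end{document}
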